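\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{langconjecture}{Lang's Height Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Qbar}{\overline{\QQ}}

\title[Canonical heights and poles of the $j$-invariant]{Canonical heights on elliptic curves and the number of poles of the $j$-invariant}
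\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a function field of any genus and of characteristic different from $2$. We show that if its $j$-invariant has $s$ poles, then every non-torsion point satisfies $\hh(P) \ge h(j)/576s^2$. Over number fields the same inequality holds up to an error $O(h(j)^{1-\theta})$ which does not depend on the field. Consequently Lang's height inequality holds with the constant $1/2800s^2$ as soon as $h(E)$ exceeds a fixed power of $2s$. Earlier bounds decay like $s^{-3}$, and we show that $s^{-2}$ is the correct order for a bound independent of the field. The new ingredient is a comparison of $P$ with its images under the isogenies of degree $2$, which bounds the energy of the positions of $P$ in the degenerate fibres.
\end{abstract}

\maketitle

\section{Introduction}

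A theorem of Silverman \cite{Sil81} concerns elliptic curves over a number field whose $j$-invariants have a bounded number of primes in the denominator. On such curves, the canonical height of a non-torsion point is at least a constant multiple of the height of the curve. Lang conjectured that no hypothesis on $j$ is needed. Between the theorem and the conjecture lies a quantitative question: how quickly does the constant decay as the number of primes grows?

To discuss it, let $K$ be a number field or the function field of a curve over an algebraically closed field, and let $E/K$ have invariant $j$. Write the logarithmic height of $j$ as a sum of local terms,
\[
h(j) = \sum_v \ell_v, \qquad \ell_v = n_v \log^+|j|_v .
\]
For a number field, $n_v = [K_v:\QQ_v]/[K:\QQ]$. For a function field, $n_v=1$ and $\log|\cdot|_v = -\operatorname{ord}_v$. We call $v$ a \emph{pole} of $j$ if $\ell_v>0$; archimedean places are allowed. The canonical height is normalised as
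\[
\hh(P) = \frac12 \lim_{n\to\infty} \frac{h(x([n]P))}{n^2}.
\]

The best bounds we know of come from the averaging method of Hindry and Silverman \cite{HS88,HS90} and from the work of David \cite{David}. One applies the box principle to the multiples of $P$ at a single place, and shows that little is lost at the others. Apart from logarithmic factors, the outcome is
\begin{equation}
\label{eqn:old}
\hh(P) \gg \frac{\max_v \ell_v^3}{h(j)^2} \ge \frac{h(j)}{s^3},
\end{equation}
where $s$ is the number of poles. In this paper, we make all the poles contribute at once, so that the maximum in \eqref{eqn:old} becomes a sum.

\begin{theorem}
\label{thm:ff}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic different from $2$. Let $E/K$ be an elliptic curve whose $j$-invariant is non-constant and has $s$ poles. Then every non-torsion $P \in E(K)$ satisfies
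\[
\hh(P) \ge \frac{1}{576}\,\frac{\sum_v \ell_v^3}{h(j)^2} \ge \frac{h(j)}{576\,s^2}.
\]
In characteristic $2$, the same holds with $659$ in place of $576$.
\end{theorem}

\begin{theorem}
\label{thm:nf}
There are effective absolute constants $C$ and $\theta>0$ such that for every number field $K$, every elliptic curve $E/K$ with $h(j) \ge 1$, and every non-torsion $P\in E(K)$,
\[
\hh(P) \ge \frac{1}{576}\,\frac{\sum_v \ell_v^3}{h(j)^2} - C\,h(j)^{1-\theta}.
\]
\end{theorem}

Neither the genus, the degree nor the discriminant of $K$ appears in these statements. Among bounds with this uniformity, the exponent of $s$ is now the right one.

\begin{theorem}
\label{thm:sharp}
There is an absolute constant $C$ with the following property. For every $s\ge1$ there are elliptic curves over number fields, with $h(j)$ arbitrarily large and with $j$ having at most $s$ poles, which have a rational point $P$ satisfying
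\[
0 < \hh(P) \le C\,\frac{h(j)}{s^2}.
\]
The same is true over complex function fields.
\end{theorem}

We now return to Lang's conjecture. For $E$ over a number field $K$, with minimal discriminant $\mathcal{D}$, put
\[
h(E) = \max\left\{ h(j),\ \frac{\log N_{K/\QQ}\mathcal{D}}{[K:\QQ]},\ 1 \right\}.
\]

\begin{langconjecture}[{\cite[p.~92]{Lang}, \cite[Conjecture VIII.9.9]{AEC}}]
For each number field $K$ there is a $c>0$ such that $\hh(P) \ge c\,h(E)$ for all elliptic curves $E/K$ and all non-torsion $P \in E(K)$.
\end{langconjecture}

Theorem \ref{thm:nf} gives the following form of Silverman's theorem.

\begin{corollary}
\label{cor:lang}
There is an effective absolute constant $A$ with the following property. Let $s \ge 1$, and let $E$ be an elliptic curve over a number field $K$ whose $j$-invariant has at most $s$ poles. If $h(E) \ge (2s)^A$, then every non-torsion $P \in E(K)$ satisfies
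\[
\hh(P) \ge \frac{h(E)}{2800\,s^2}.
\]
\end{corollary}

The conjecture itself remains open. It is not contradicted by Theorem \ref{thm:sharp}, in which the field varies with $s$. We have not computed $A$ or $\theta$, and our results over number fields add nothing to \eqref{eqn:old} when $h(E)$ is small compared with $s$.

Other known bounds depend on different invariants. Hindry and Silverman \cite{HS88} give a constant depending on the Szpiro ratio and the degree of $K$, and Petsche \cite{Petsche} made that dependence polynomial. Over a function field of characteristic zero, \cite{HS88} proves Lang's conjecture with a constant depending on the genus. This has recently been extended to abelian varieties by Looper and Yap \cite{LY} and by Gao and Gu \cite{GG}, again with constants depending on the field.

The proofs rest on Tate's formula for the local height at a pole $v$. It involves the periodic second Bernoulli polynomial $B$, evaluated at the \emph{position} $\alpha_v(P) \in \RR/\ZZ$. At a place of split multiplicative reduction, the position records the component of the N\'eron model met by $P$. The positions $\pm\alpha_v(P)$, weighted by the $\ell_v$, form a probability measure $\mu$. A measure with few atoms has large energy $\iint B(t-t')\,d\mu\,d\mu$, and we would like to bound this energy by $\hh(P)/h(j)$.

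The energy pairs the position at one place with the position at another, so it is not a sum of local terms. Over a function field one can nevertheless reach it by comparing $P$ with its conjugates over the $j$-line. The difficulty is that $P$ is one of its own conjugates, and the resulting diagonal term may swamp everything else. We compare $P$ instead with its images under the three isogenies of degree $2$. These have a different height, so there is no diagonal term, and yet two thirds of their weight lies at the original positions. The idea of testing a small point against its image under a correspondence is familiar from Dobrowolski's work \cite{Dob}. The use of the Fourier expansion of $B$ goes back to \cite{HS88,HS90}; see also \cite{Sil24}.

A number field has no $j$-line beneath it, so we deduce Theorem \ref{thm:nf} from the geometric case. An inequality of heights which holds on curves in a surface makes a divisor pseudoeffective, and therefore nearly holds at algebraic points. This principle underlies the work of Ben Yaacov and Hrushovski \cite{BH} on globally valued fields. We need a version with polynomial errors, which we obtain from vanishing theorems and a Koszul complex, in the manner of Ein and Lazarsfeld \cite{EL}.

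Section \ref{sec:local} recalls what we need about local heights, and Section \ref{sec:energy} treats the energy of measures on the circle. Section \ref{sec:isog} contains the comparison with isogenous curves and the proof of Theorem \ref{thm:ff}. Sections \ref{sec:pseff} and \ref{sec:nf} carry the result over to number fields. Section \ref{sec:app} proves Corollary \ref{cor:lang} and gives an application to integral points. The examples of Section \ref{sec:examples} prove Theorem \ref{thm:sharp}.

\section{Preliminaries on local heights}
\label{sec:local}

Our reference is \cite[Chapters V and VI]{ATAEC}. All implied constants in this paper are absolute and effective. Let $B$ be the function on $\RR/\ZZ$ equal to $t^2-t+\frac16$ on $[0,1]$. It is even, takes values in $[-\frac1{12},\frac16]$, and has the expansion
\begin{equation}
\label{eqn:fourier}
B(t) = \sum_{m \ge 1} \frac{\cos 2\pi m t}{\pi^2m^2}.
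\end{equation}

For $P \ne \OO$ we have $\hh(P) = \sum_v n_v\lambda_v(P)$, where the N\'eron local height $\lambda_v$ is independent of the Weierstrass equation and is unchanged by extension of the field. At a pole $v$, and at every archimedean place, $E$ is isomorphic over $\overline{K}_v$ to a Tate curve $\overline{K}_v^*/q^\ZZ$. At an archimedean place we fix a choice with $|q| \le e^{-\pi\sqrt3}$.

\begin{definition}
If $P$ corresponds to $u \in \overline{K}_v^*$, its \emph{position} at $v$ is
\[
\alpha_v(P) = \frac{\log|u|_v}{\log|q|_v} \in \RR/\ZZ .
\]
This is a homomorphism in $P$, determined up to sign when $v$ is a pole. If $h(j)>0$, we put
\[
w_v = \frac{\ell_v}{h(j)}, \qquad
\mu_P = \sum_v \frac{w_v}{2}\left(\delta_{\alpha_v(P)} + \delta_{-\alpha_v(P)}\right), \qquad
\eps(P) = \frac{\hh(P)}{h(j)},
\]
the sum being over the poles.
\end{definition}

Thus $\mu_P$ is an even probability measure. Both $\mu_P$ and $\eps(P)$ are unchanged by finite extension of $K$, and $\mu_{[n]P} = [n]_*\mu_P$.

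Let $v$ be non-archimedean. Over $\overline{K}_v$, choose Tate's equation for $E$ if $v$ is a pole, and an equation with good reduction otherwise. Then \cite[Theorems VI.4.1 and VI.4.2]{ATAEC} give
\begin{equation}
\label{eqn:tate}
\lambda_v(P) = \tfrac12\log^+|x(P)|_v + \tfrac12 B(\alpha_v(P))\log^+|j|_v ,
\end{equation}
where the last term is read as zero if $v$ is not a pole. Summing over $v$, we obtain the following.

\begin{lemma}
\label{lemma:basic}
Over a function field, if $j$ is non-constant and $P \neq \OO$, then $\eps(P) \ge \frac12\int B\,d\mu_P$.
\end{lemma}

In characteristic zero we will also want to recover $\mu_P$ from ordinary Weil heights. With the usual notation \cite[Section III.1]{AEC}, the quantity
\[
\xi(P) = \frac{(12x(P)+b_2)^6}{\Delta}
\]
is independent of the Weierstrass equation. For non-torsion $P$, put
\[
H_0 = h(j), \qquad H_n = h\bigl(1 : j : \xi([n]P)\bigr) \quad (n\ge1).
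\]

\begin{lemma}
\label{lemma:weil}
Let $K$ be a number field, $h(j)>0$, and $P$ non-torsion. For $n \ge 1$,
\begin{equation}
\label{eqn:weil}
H_n = H_0 + 12n^2\,\hh(P) - 6H_0\int B(nt)\,d\mu_P(t) + O(1).
\end{equation}
Over a complex function field, the same holds with no error term.
\end{lemma}

\begin{proof}
Replacing $P$ by $[n]P$, we may take $n=1$. Put
\[
d_v = \frac1{12}\log\frac{\max\{1,|j|_v,|\xi(P)|_v\}}{\max\{1,|j|_v\}}
= \frac1{12}\log^+\frac{|12x(P)+b_2|_v^6}{\max\{|c_4|_v^3,|\Delta|_v\}},
\]
so that $\sum_v n_vd_v = (H_1-H_0)/12$. It suffices to prove that
\begin{equation}
\label{eqn:localform}
\lambda_v(P) = d_v + \tfrac12B(\alpha_v(P))\log^+|j|_v + O(\kappa_v),
\end{equation}
where $\kappa_v=1$ if $v$ is archimedean and $\kappa_v = -\log|12|_v$ otherwise.

If $v$ is non-archimedean, the equation used in \eqref{eqn:tate} has $|b_2|_v\le1$ and $\max\{|c_4|_v^3,|\Delta|_v\}=1$. Hence $d_v$ differs from $\frac12\log^+|x(P)|_v$ by at most $\kappa_v/2$.

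Let $v$ be archimedean, and use Tate's equation. On the disc $|q|\le e^{-\pi\sqrt3}$ we have $|\Delta| \asymp |q|$ and $\max\{|c_4|^3,|\Delta|\}\asymp1$. Therefore $\log^+|j| = -\log|q|+O(1)$. Changing the sign of $P$ if necessary, we may assume $|q|^{1/2}\le|u|\le1$. The series for $x$ then gives $x(P) = u/(1-u)^2+O(1)$, so $d_v = -\log|1-u|+O(1)$. By \cite[Theorem VI.3.4]{ATAEC},
\[
\lambda_v(P) = -\tfrac12B(\alpha_v(P))\log|q| - \log|1-u| - \sum_{k\ge1}\log|(1-q^ku)(1-q^ku^{-1})|.
\]
The last sum is $O(1)$, and \eqref{eqn:localform} follows.
\end{proof}

\section{Energy of measures on the circle}
\label{sec:energy}

For finite even measures $\mu,\mu'$ on $\RR/\ZZ$, write $\widehat\mu(m) = \int\cos 2\pi mt\,d\mu(t)$. By \eqref{eqn:fourier}, their mutual energy is
\begin{equation}
\label{eqn:energy}
I(\mu,\mu') = \iint B(t-t')\,d\mu(t)\,d\mu'(t') = \sum_{m\ge1}\frac{\widehat\mu(m)\widehat{\mu'}(m)}{\pi^2m^2}.
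\end{equation}

\begin{lemma}
\label{lemma:energy}
Let $\mu = \sum_v \frac12 w_v(\delta_{\alpha_v}+\delta_{-\alpha_v})$ be a probability measure, where the sum is finite and $w_v \ge 0$. Let $p$ be a positive integer, and put $\nu = p\mu+[p]_*\mu$. Then
\[
\frac{p^3+1}{24(p+1)}\sum_v w_v^3 \;\le\; I(\nu,\nu) \;\le\; 2p\,I(\mu,\nu).
\]
\end{lemma}

\begin{proof}
The $m$-th coefficient of $[p]_*\mu$ is $\widehat\mu(pm)$. So \eqref{eqn:energy} shows that the energy of $[p]_*\mu$ is at most $p^2I(\mu,\mu)$, and
\[
I(\nu,\nu) \le 2p^2I(\mu,\mu) + 2p\,I(\mu,[p]_*\mu) = 2p\,I(\mu,\nu).
\]

For the lower bound, note that $\nu$ has mass $p+1$. Let $g$ be the function of mean zero on $\RR/\ZZ$ with $dg = \nu-(p+1)\,dt$. By Parseval's formula, $I(\nu,\nu) = 2\int g^2\,dt$. The function $g$ has slope $-(p+1)$ between the atoms of $\nu$, and jumps by $a$ at an atom of mass $a$. At such an atom $g^3$ jumps by at least $a^3/4$, because $(y+a)^3-y^3\ge a^3/4$ for all real $y$. The total change of $g^3$ around the circle is zero. Hence
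\[
3(p+1)\int g^2\,dt \ge \frac14\sum a^3,
\]
where the sum is over the masses of the atoms.

The measure $\nu$ is made of masses $pw_v/2$ at $\pm\alpha_v$ and $w_v/2$ at $\pm p\alpha_v$. Coincidences among these points only increase the sum of the cubes. Thus $\sum a^3\ge\frac14(p^3+1)\sum_vw_v^3$, which gives the result.
\end{proof}

\section{Isogenies and the central inequality}
\label{sec:isog}

In this section $k$ is an algebraically closed field. By a \emph{pair} over $k$ we mean an elliptic curve with non-constant $j$-invariant over the function field of some curve over $k$, together with a non-torsion rational point. For a pair $(E,P)$ we have $\eps(P)>0$ by the Lang--N\'eron theorem. We first compare two pairs, which need not be defined over the same function field.

\begin{lemma}
\label{lemma:two}
If $(E,P)$ and $(E',P')$ are pairs over $k$ with $\eps(P)\ne\eps(P')$, then
\[
I(\mu_P,\mu_{P'}) \le 2\bigl(\eps(P)+\eps(P')\bigr).
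\]
\end{lemma}

\begin{proof}
Fix an elliptic curve $\EE$ over $k(J)$ with invariant $J$. Embed the two function fields in an algebraic closure of $k(J)$ so that $j(E)$ and $j(E')$ both map to $J$. Over a suitable finite normal extension $L/k(J)$, both curves become isomorphic to $\EE$. We may therefore regard $P$ and $P'$ as points of $\EE(L)$. This changes neither the measures nor the values of $\eps$.

The group $G=\operatorname{Aut}(L/k(J))$ permutes the poles of $J$ in $L$ transitively, so they all have the same weight. Let $\alpha$ be the position at one of them. For $R\in\EE(L)$, the positions of $R$ at the various poles are, up to sign, the $\alpha(\sigma R)$ with $\sigma\in G$, and each pole arises from the same number of elements $\sigma$. Hence $\mu_R$ is the image under $\alpha$ of the uniform measure on the orbit of $R$ under $G\times\{\pm1\}$.

Let $Z$ and $Z'$ be the orbits of $P$ and $P'$. They are disjoint, since $\eps$ is constant on each orbit. For $z\in Z$ and $z'\in Z'$, Lemma \ref{lemma:basic} gives
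\[
\eps(z-z') \ge \frac1{2|G|}\sum_{\sigma\in G}B\bigl(\alpha(\sigma z)-\alpha(\sigma z')\bigr).
\]
Average this over $Z\times Z'$. As $\eps$ is a quadratic form and $Z=-Z$, the left side has mean $\eps(P)+\eps(P')$. As $G$ permutes $Z\times Z'$, the right side has mean $\frac12I(\mu_P,\mu_{P'})$.
\end{proof}

\begin{proposition}
\label{prop:central}
Let $(E,P)$ be a pair over $k$, let $p$ be a prime different from the characteristic, and let $\nu = p\mu_P+[p]_*\mu_P$. Then
\[
I(\nu,\nu) \le 4p(p+1)^2\,\eps(P).
\]
\end{proposition}

\begin{proof}
Extend the field so that $E$ is semistable and $E[p]$ is rational. Let $\varphi_i\colon E\to E_i$, for $0\le i\le p$, be the quotients by the subgroups of order $p$, and put $P_i=\varphi_i(P)$.

An isogeny of degree prime to the characteristic is \'etale on N\'eron models, so it identifies their Hodge bundles. For a semistable curve, $h(j)$ is $12$ times the degree of this bundle. Hence $h(j(E_i))=h(j(E))$; see also \cite{GP}. Since $\hh(P_i)=p\,\hh(P)$, we have
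\[
\eps(P_i) = p\,\eps(P) \ne \eps(P).
\]

The curves $E_i$ have the same poles as $E$. At such a pole, let $(E,P)$ have Tate parameters $(q,u)$. The quotient by the $p$-th roots of unity has parameters $(q^p,u^p)$, so its weight is $pw_v$ and its position is $\alpha_v(P)$. Each of the other $p$ quotients has parameters $(q^{1/p},u)$ for some $p$-th root of $q$, so its weight is $w_v/p$ and its position is $p\,\alpha_v(P)$. Summing over the poles, we find
\[
\sum_{i=0}^p\mu_{P_i} = p\mu_P+[p]_*\mu_P = \nu.
\]
Apply Lemma \ref{lemma:two} to $P$ and each $P_i$, and add. This gives
\[
I(\mu_P,\nu)\le2(p+1)^2\eps(P).
\]
The upper bound of Lemma \ref{lemma:energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ff}]
By Proposition \ref{prop:central} and the lower bound of Lemma \ref{lemma:energy},
\[
\eps(P)\ge\frac{p^3+1}{96\,p\,(p+1)^3}\sum_vw_v^3 .
\]
The constant is $1/576$ for $p=2$, and $7/4608>1/659$ for $p=3$. Since $\sum_v w_v=1$, H\"older's inequality gives $\sum_v w_v^3\ge s^{-2}$.
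\end{proof}

\section{Heights and pseudoeffective divisors}
\label{sec:pseff}

This section is independent of elliptic curves. From now on, $C$ denotes an effective absolute constant, which may change from one occurrence to the next. The \emph{size} of a polynomial over $\ZZ$ is the larger of its degree and the logarithm of the sum of the absolute values of its coefficients. The height of a form over $\Qbar$ is the projective height of its coefficients.

\begin{lemma}
\label{lemma:pseff}
Let $T\ge2$ be an integer. Let $g=(g_i)_{i\ge0}$ and $g'=(g_i')_{i\ge0}$ be finite tuples of ternary forms over $\ZZ$, of degrees $e$ and $e'$ respectively, and all of size at most $T$. Let $V$ be either $\PP^2$, or an irreducible curve $G=0$ over $\Qbar$ where $G$ has degree and height at most $T$. Assume that $g_0g_0'$ does not vanish identically on $V$.

Let $\pi\colon X\to V$ be a resolution on which $g$ and $g'$ define morphisms to projective spaces, and let $D$ and $D'$ be the pullbacks of a hyperplane. Suppose that $D-D'$ is pseudoeffective. Then there is a form $F$ of degree and height at most $T^C$, not vanishing identically on $V$, such that
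\[
h(g'(z)) \le h(g(z)) + \frac{h(z)}{T} + T^C
\]
for all $z\in V(\Qbar)$ with $F(z)g_0(z)g_0'(z)\neq0$.
\end{lemma}

\begin{proof}
Let $\gamma=\deg G$. If $V=\PP^2$, put $G=0$ and $\gamma=0$. Let $L$ be the pullback of a line to $X$; it is nef and big. We have $\pi_*\OO(K_X)\subset\omega_V=\OO_V(\gamma-3)$. So for each $t$ the space $H^0(K_X+tL)$ embeds in the forms of degree $t+\gamma-3$ modulo $G$, compatibly with multiplication by forms. Removing the fixed parts from $g$ and $g'$ gives sections $s_i$ and $s_i'$ which generate $\OO(D)$ and $\OO(D')$. Put $m=3T^2$ and $N=m(D-D')$.

\smallskip
{\bf Step 1: there is a non-zero $\sigma\in H^0(K_X+N+3L)$.} If $X$ is a curve, then $\deg N\ge0$ and this follows from the Riemann--Roch theorem.

Let $X$ be a surface. The divisor $N+L$ is big, so it is numerically the sum of an ample $\QQ$-divisor and an effective $\QQ$-divisor $\Gamma_0$. Choose a point $o$ outside $\Gamma_0$ and outside the exceptional locus of $\pi$. Let $\Gamma_1\equiv2L$ be $\frac23$ times the pullback of three general lines through $\pi(o)$. Then $\Gamma_1$ has multiplicity $2$ at $o$, and multiplicity less than $1$ at the other points near $o$. Hence $o$ is an isolated zero of the multiplier ideal $\mathcal{J}$ of $\Gamma_0+\Gamma_1$. Since $N+3L-\Gamma_0-\Gamma_1$ is ample, Nadel's theorem \cite[Theorem 9.4.8]{Laz} gives
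\[
H^1(\OO(K_X+N+3L)\otimes\mathcal{J})=0.
\]
So some section of $K_X+N+3L$ is non-zero at $o$.

\smallskip
{\bf Step 2: a system of linear equations.} Three general linear combinations of the $s_i$ have no common zero on $X$. Put $N_r=K_X+rD+3L$. For $r\ge3$, the Koszul complex
\[
0\to\OO(N_{r-3})\to\OO(N_{r-2})^{3}\to\OO(N_{r-1})^{3}\to\OO(N_r)\to0
\]
is exact. For $r\ge0$ the divisor $rD+3L$ is nef and big, so $N_r$ has no higher cohomology by the Kawamata--Viehweg theorem \cite[Theorem 4.3.1]{Laz}. The last map of the complex is therefore surjective on global sections. By induction, $H^0(N_m)$ is spanned by the products of $H^0(N_2)$ with the monomials of degree $m-2$ in the $s_i$.

Let $W$ be the span of the forms
\begin{equation}
\label{eqn:span}
(\text{a product of $m-2$ of the $g_i$})\cdot(\text{a monomial of degree $2e+\gamma$}).
\end{equation}
After we restore $m$ times the fixed part of $g$, the section $\sigma s_i'^m$ of $N_m$ is represented by a form $F_i\in W$. Moreover $F_0\not\equiv0$ and $F_0g_i'^m\equiv F_ig_0'^m$ modulo $G$. Let $W'$ be the space of forms of degree $m(e+e')+\gamma$ spanned by $g_0'^mW$ and the multiples of $G$. We have shown that the linear conditions
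\begin{equation}
\label{eqn:system}
F g_i'^m\in W'\quad\text{for all }i
\end{equation}
have a solution $F$ of degree $me+\gamma$ which is not a multiple of $G$.

\smallskip
{\bf Step 3: heights.} If $G\ne0$, scale it so that one coefficient is $1$. Call a number \emph{controlled} if it is the value, at the coefficients of $G$, of a polynomial over $\ZZ$ of size at most $T^C$. Any family of controlled numbers has affine height at most $T^C$, however many members it has. A determinant of order at most $T^C$ with controlled entries is controlled, with a larger $C$.

All our spaces of forms have dimension at most $T^C$. Choose a basis of $W'$ from among the products of $g_0'^m$ with the forms \eqref{eqn:span} and the products of $G$ with monomials. Membership in $W'$ is expressed by the vanishing of minors, so \eqref{eqn:system} is a system of linear equations in $F$ with controlled coefficients. By Cramer's rule, its space of solutions has a basis with controlled coefficients. Some member $F$ of that basis is not a multiple of $G$.

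By Cramer's rule again, there is a non-zero minor $\delta$, independent of $i$, such that each $\delta Fg_i'^m$ has controlled coordinates in the basis of $W'$. Now evaluate at $z$, where $G$ vanishes. Each number
\[
\delta F(z)\,g_0'(z)^{-m}\cdot g_i'(z)^m
\]
is a combination, with controlled coefficients, of at most $T^C$ values of the forms \eqref{eqn:span}. The factor before the dot is non-zero and independent of $i$. Estimating at each place and using the product formula, we obtain
\[
m\,h(g'(z))\le(m-2)\,h(g(z))+(2e+\gamma)\,h(z)+T^C.
\]
Since $2e+\gamma\le3T$, division by $m$ gives the lemma.
\end{proof}

\section{Number fields}
\label{sec:nf}

We now show that a linear inequality between $\eps(P)$ and $\mu_P$ passes from function fields to number fields.

\begin{proposition}
\label{prop:transfer}
Let $M\ge2$ be an integer, and let
\[
f(t)=\sum_{m=0}^Mf_m\cos2\pi mt,
\]
with $f_m$ real and $|f_m|\le M$. Suppose that $\int f\,d\mu_P\le72\,\eps(P)$ for every pair $(E,P)$ over $\CC$. Then every non-torsion point $P$ on an elliptic curve over a number field, with $h(j)>0$, satisfies
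\[
h(j)\int f\,d\mu_P\le72\,\hh(P)+\frac{C}{M}\bigl(\hh(P)+h(j)\bigr)+M^C.
\]
\end{proposition}

\begin{proof}
Write $h=h(j)=H_0$, $\hh=\hh(P)$ and $\Lambda=72\,\hh-h\int f\,d\mu_P$.

\smallskip
{\bf Step 1: expression in Weil heights.} The calculation in this step applies both to number fields and to pairs over $\CC$. For the latter, the error terms that involve neither $h$ nor $\hh$ are absent.

M\"obius inversion of \eqref{eqn:fourier} gives
\[
\cos2\pi mt=\pi^2\sum_{r\ge1}\frac{\operatorname{mob}(r)}{r^2}B(rmt),
\]
where $\operatorname{mob}$ is the M\"obius function. Truncating at $r\le M^3$, we get
\[
f(t)=f_0+\sum_{1\le n\le M^4}\gamma_nB(nt)+O(1/M),\qquad\sum_n|\gamma_n|\ll M^2.
\]
By Lemma \ref{lemma:weil}, it follows that
\[
\Lambda=\rho\,\hh+\sum_{0\le n\le M^4}\rho_nH_n+O(h/M+M^2),
\]
where $\rho\ll M^{10}$ and $\rho_n\ll M^2$ depend only on $f$. The same lemma gives $\hh=H_R/12R^2+O((h+1)/R^2)$. We use this with $R=M^6$ to eliminate $\hh$, and then round each coefficient to a multiple of $M^{-17}$. As $H_n\ll n^2\hh+h+1$, the result is a combination of the $H_n$ which differs from $\Lambda$ by at most
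\[
C_1(\hh+h)/M+C_1M^2,
\]
for an absolute integer $C_1$.

Finally we add $C_1(H_0+H_1)/M$. By \eqref{eqn:weil}, we have $H_0+H_1\ge\hh+h$ for pairs over $\CC$. We arrive at integers $c_0,\dots,c_R$, depending only on $f$ and with $\sum|c_n|\le M^C$, such that
\begin{equation}
\label{eqn:geom}
\sum_nc_nH_n\ge M^{17}\Lambda\ge0\qquad\text{for all pairs over }\CC,
\end{equation}
while over number fields
\begin{equation}
\label{eqn:arith}
M^{-17}\sum_nc_nH_n=\Lambda+O\bigl((\hh+h)/M+M^2\bigr).
\end{equation}

\smallskip
{\bf Step 2: the plane of pairs.} Consider the curve
\[
\EE\colon y^2=x^3+3J(1728-J)x+2J(1728-J)^2,
\]
which has invariant $J$, and regard $(J,x)$ as affine coordinates on $\PP^2$. In terms of the division polynomials, $x([n]P)=\phi_n/\Psi_n^2$ with $\phi_n,\Psi_n^2\in\ZZ[J,x]$. Thus $H_0$ is the height of the tuple $(1,J)$, and $H_n$ is the height of the tuple
\[
\bigl(\Delta\Psi_n^{12},\ J\Delta\Psi_n^{12},\ (12\phi_n)^6\bigr).
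\]
The usual recurrences show that these polynomials have size at most $(2n)^C$. Homogenise each tuple to a common degree.

Let $g$ be the tensor product of these tuples, the $n$-th being taken $\max\{c_n,0\}$ times, and let $g_0$ be the product of their first entries. Define $g'$ and $g_0'$ in the same way from $\max\{-c_n,0\}$. These forms have size at most $M^C$, and
\[
\sum_nc_nH_n=h(g)-h(g').
\]

Let $Y$ be an irreducible complex curve in the affine plane on which $J$ is non-constant and no $\Psi_n^2$ vanishes identically. Its generic point gives a pair over $\CC$, defined over an extension of $\CC(Y)$ of degree at most $2$. In the notation of Lemma \ref{lemma:pseff}, inequality \eqref{eqn:geom} says that $D-D'$ has non-negative degree on the smooth model of $Y$.

This applies in particular to a very general member of any very ample linear system on a resolution of $\PP^2$. The pseudoeffective cone of a surface is dual to its ample cone. Hence $D-D'$ is also pseudoeffective when $V=\PP^2$.

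\smallskip
{\bf Step 3: specialisation.} Now let $(E,P)$ be defined over a number field. Since $|f|\ll M^2$, the proposition is trivial whenever $h\le M^C$. In particular, we may assume $j\ne0,1728$. Then $E$ is isomorphic over $\Qbar$ to the fibre of $\EE$ at $J=j$, and $P$ gives a point $z=(j,x)$ of the plane. As $P$ is non-torsion, no $\Psi_n^2$ vanishes at $z$, and $g_0(z)g_0'(z)\ne0$. From $(12x)^6=\xi(P)\Delta$ and \eqref{eqn:weil}, we have $h(z)\ll\hh+h+1$. In view of \eqref{eqn:arith}, it is enough to prove that either $h \le M^C$ or
\begin{equation}
\label{eqn:goal}
h(g(z))-h(g'(z))\ge-h(z)-M^C.
\end{equation}

Apply Lemma \ref{lemma:pseff} to $V=\PP^2$, with $T$ a suitable fixed power of $M$, and let $F$ be the resulting form. If $F(z)\ne0$, then \eqref{eqn:goal} holds.

Otherwise, let $G$ be an irreducible factor of $F$ over $\Qbar$ which vanishes at $z$. By Gelfond's inequality, its degree and height are at most $M^C$. If $J$ is constant on the curve $G=0$, then this curve is the line $J=j$, and $h\le M^C$. If not, Step 2 allows us to apply Lemma \ref{lemma:pseff} to this curve, with a larger fixed power of $M$. We obtain a form $F'$ prime to $G$, of degree and height at most $M^C$.

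If $F'(z)\ne0$, then \eqref{eqn:goal} holds. If $F'(z)=0$, then $j$ is a root of the resultant of $G$ and $F'$ with respect to $x$. This is a non-zero polynomial in $J$ of degree and height at most $M^C$, so again $h\le M^C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nf}]
We may assume that $\hh(P)\le h(j)$. Let $\nu=2\mu_P+[2]_*\mu_P$ and $\beta_m=\widehat\nu(m)$, so that $|\beta_m|\le3$. For an integer $N\ge1$, put
\[
f(t)=\sum_{m=1}^N\frac{2\beta_m(2\cos2\pi mt+\cos4\pi mt)-\beta_m^2}{\pi^2m^2}.
\]
This has degree at most $M=2N$, and its coefficients are less than $2$ in absolute value.

Let $(E',P')$ be any pair over $\CC$, and define $\nu'$ and $\beta_m'$ from it in the same way. Since $2\beta_m\beta_m'-\beta_m^2\le\beta_m'^2$, Proposition \ref{prop:central} with $p=2$ gives
\[
\int f\,d\mu_{P'}\le I(\nu',\nu')\le72\,\eps(P').
\]
So Proposition \ref{prop:transfer} applies to $f$. On the other hand, by Lemma \ref{lemma:energy},
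\[
\int f\,d\mu_P=\sum_{m=1}^N\frac{\beta_m^2}{\pi^2m^2}\ge I(\nu,\nu)-\frac1N\ge\frac18\sum_vw_v^3-\frac1N.
\]
Therefore
\[
72\,\hh(P)\ge\frac{h(j)}8\sum_vw_v^3-\frac{C_2\,h(j)}{N}-(2N)^{C_2}
\]
for an absolute $C_2$. Take $\theta=1/(C_2+1)$ and $N=\lceil h(j)^\theta\rceil$.
\end{proof}

\section{Applications}
\label{sec:app}

\subsection{Lang's inequality}

To pass from $h(j)$ to $h(E)$, we must account for the places of additive reduction. As in \cite{Sil81}, these only help.

\begin{proof}[Proof of Corollary \ref{cor:lang}]
Put $\mathfrak{d}=[K:\QQ]^{-1}\log N_{K/\QQ}\mathcal{D}$. Suppose first that $\mathfrak{d}\le4h(j)$, so that $h(E)\le4h(j)$. For $A$ large enough, Theorem \ref{thm:nf} gives
\[
\hh(P)\ge\frac{h(j)}{576\,s^2}-C\,h(j)^{1-\theta}\ge\frac{h(j)}{700\,s^2}\ge\frac{h(E)}{2800\,s^2}.
\]

Now suppose that $\mathfrak{d}>4h(j)$, so that $h(E)=\mathfrak{d}$. Let $Q=[12]P$, and let $\Delta_v$ be the minimal discriminant at a finite place $v$. Unless the reduction is split multiplicative, the component group has order at most $4$. In that case $Q$ has non-singular reduction, and $\lambda_v(Q)\ge-\frac1{12}\log|\Delta_v|_v$ by \cite[Theorem VI.4.1]{ATAEC}. At a split multiplicative place, \eqref{eqn:tate} gives
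\[
\lambda_v(Q)\ge-\tfrac1{24}\log|j|_v=-\tfrac1{12}\log|\Delta_v|_v-\tfrac18\log|j|_v.
\]
At an archimedean place, \eqref{eqn:localform} gives $\lambda_v(Q)\ge-\frac1{24}\log^+|j|_v-O(1)$. Adding these,
\[
144\,\hh(P)\ge\frac{\mathfrak{d}}{12}-\frac{h(j)}8-O(1)\ge\frac{5}{96}\,h(E)-O(1).
\]
Since $144\cdot96/5<2800$, the result follows for $A$ large enough.
\end{proof}

\subsection{Integral multiples of a point}

Stange \cite[Theorem 1]{Stange} proved that there are absolute constants $C$ and $C'$ with the following property. Let $E/\QQ$ be in minimal Weierstrass form, let $P\in E(\QQ)$ be non-torsion, and put $r=h(E)/\hh(P)$. Then $[n]P$ is integral for at most one $n>\max\{Cr\log r,\,C'\}$, and such an $n$ is prime. Corollary \ref{cor:lang} bounds $r$, and we obtain the following.

\begin{corollary}
Let $E/\QQ$ be in minimal Weierstrass form, with fewer than $s$ primes dividing the denominator of $j$, and with $h(E)\ge(2s)^A$. For each non-torsion $P\in E(\QQ)$, at most one integer $n>Cs^2\log 2s$ makes $[n]P$ integral, and such an $n$ is prime.
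\end{corollary}

\section{Examples}
\label{sec:examples}

The first example proves Theorem \ref{thm:sharp}, and the second tests the constant $576$.

\begin{example}
Consider the curve and point
\[
E\colon y^2=x^3-ax+a,\qquad Q=(1,1),\qquad a=\frac{27j}{4(j-1728)}.
\]
The curve has invariant $j$. When $a=1$ we have $x([6]Q)=\frac14$, so $Q$ has infinite order by the Lutz--Nagell theorem. It therefore has infinite order over $\QQ(j)$.

Now take $j=5^{-m}$ with $m$ a large integer. The only pole of $j$ in $\QQ$ is $5$. The point $Q$ is non-torsion by the specialisation theorem \cite[Theorem III.11.4]{ATAEC}. Since $\xi(Q)$ is a fixed rational function of $j$, Lemma \ref{lemma:weil} gives $\hh(Q)\ll h(j)$. This proves Theorem \ref{thm:sharp} for $s<28$.

For $s\ge28$, choose a prime $n$ with $s/4<n\le s/2$, and take $m$ prime to $n$. Let $[n]P=Q$ and $K=\QQ(P)$. Then
\[
0<\hh(P)=\frac{\hh(Q)}{n^2}\ll\frac{h(j)}{s^2}.
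\]
The poles of $j$ in $K$ are the places above $5$, and it remains to count them.

Since $n\nmid m$, an inertia group at $5$ contains an element $\sigma$ which acts on $E[n]$ as a non-trivial unipotent matrix \cite[Proposition V.6.1]{ATAEC}. On the $n^2$ solutions of $[n]P=Q$, it acts as an affine transformation of $\FF_n^2$ with this linear part. Such a transformation has order $n$ and at most $n$ fixed points, so it has fewer than $2n$ orbits. The places of $K$ above $5$ correspond to the orbits of the decomposition group on the conjugates of $P$. Hence there are at most $2n\le s$ of them.

Over $\CC(t)$, take $j=t^{m}$ with $m$ prime to $n$. The same argument applies to the inertia group at $t=\infty$.
\end{example}

\begin{example}
There are rational elliptic surfaces over $\CC$ with singular fibres $I_5$, $I_3$, $I_2$, $I_1$, $I_1$ whose Mordell--Weil lattice is generated by a section $P$ of norm $1/30$ \cite{OS,Elkies}. In our normalisation, $\hh(P)=1/60$. Here $h(j)=12$ and $\sum_v\ell_v^3=162$, so Theorem \ref{thm:ff} gives $\hh(P)\ge1/512$. Thus the constant in the first inequality of that theorem is within a factor of $9$ of the best possible.
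\end{example}

\end{document}
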